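# 1-bounded entropy, L²-torsion, and an L²-acyclic group with a free group factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute microstates invariants of free products amalgamated over nonamenable subalgebras of free group factors. The Brown–Dykema–Jung dimension formula extends to this setting. In the critical case, the 1-bounded entropy increases by exactly the logarithm of a Fuglede–Kadison determinant. Hence 1-bounded entropy takes every value in $(0,\infty)$, and on a class of finitely presented groups it equals minus the $L^2$-torsion. We also construct a finitely generated group $\Gamma$ with $L(\Gamma)\cong L(F_2)$ whose $L^2$-Betti numbers all vanish.

## 1. Introduction

Brown, Dykema and Jung [BDJ] proved that amalgamation over a hyperfinite algebra $B$ preserves Connes embeddability. Under a regularity assumption they also proved
$$\delta_0(X_1\cup X_2)=\delta_0(X_1)+\delta_0(X_2)-\delta_0(B).$$
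Two questions motivate their work. Does counting microstates give a numerical invariant of von Neumann algebras? Which $L^2$-invariants of a group $G$ can be recovered from $L(G)$?

The best previous answers known to us are the following.

* OpenAI [O] proved that all interpolated free group factors are isomorphic; see also Shlyakhtenko [S3]. So neither $\delta_0$ nor $\beta_1^{(2)}$ is a von Neumann algebra invariant. The introduction of [S3] records as open whether the *vanishing* of $\beta_1^{(2)}(G)$ is an invariant of $L(G)$.
* Hayes's 1-bounded entropy $h$ [H], implicit in work of Jung [J2], is an invariant. It satisfies $h<\infty$ for property (T) factors [HJK] and for finitely presented sofic groups with $\beta_1^{(2)}=0$ [J3, S2]. Its only known values were $-\infty$, $0$ and $\infty$. Whether $0<h(M)<\infty$ can occur is stated as open in [HJK, §1.1].

We settle both problems.

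Let $F$ be free on $x_1,\dots,x_n$, and let $H\le F$ have basis $w_1,\dots,w_m$, with $m\geq1$. Let $J=(\partial w_k/\partial x_j)$ be the Fox Jacobian. The subgroup $H$ is *compressed* if it lies in no subgroup of smaller rank. Every subgroup of rank two is compressed. By Jaikin-Zapirain [JZ, Corollary 1.2], $H$ is compressed if and only if $J$ has rank $m$ over Linnell's division ring of operators affiliated with $L(F)$. For $m=n$ this means that $J$ is injective on $\ell^2(F)^n$. We then put
$$\log\Delta(J)=(\mathrm{Tr}\otimes\tau)(\log|J|).$$

**Theorem A.** *Let $H\le F$ be compressed. Let $P\supset L(H)$ be any Connes-embeddable tracial von Neumann algebra with separable predual, and put $M=P*_{L(H)}L(F)$.*

1. *$M$ is Connes embeddable.*
2. *If $X$ is a finite generating set of $P$ whose $*$-algebra contains $H$, then*
$$\delta_0(X\cup\{x_1,\dots,x_n\})=\delta_0(X)+n-m.$$
3. *If $m=n$, then*
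$$h(M)=h(P)+\log\Delta(J).$$

Let $\mathcal T$ be the smallest class of groups that contains all $F_r\times\mathbb Z$ and is closed under $K\mapsto K*_HF_n$, for $H$ compressed of rank $n$ in $F_n$. Write $\rho^{(2)}$ for $L^2$-torsion, with the conventions of [L].

**Corollary B.**

1. *For $G\in\mathcal T$ we have $h(L(G))=-\rho^{(2)}(G)$. Thus $L^2$-torsion is a von Neumann algebra invariant on $\mathcal T$.*
2. *Let $\varphi$ be the automorphism of $F_5=\langle p,z,u_0,u_1,u_2\rangle$ given by*
$$p\mapsto p,\qquad z\mapsto pzp^{-1},\qquad u_0\mapsto u_1\mapsto u_2\mapsto u_1^{-1}u_0^{-1}z.$$
*For every $k\ge1$,*
$$h\big(L(F_5\rtimes_{\varphi^k}\mathbb Z)\big)=\tfrac k2\log\tfrac43 .$$
*These $\mathrm{II}_1$ factors are pairwise nonisomorphic and have trivial fundamental group.*
3. *Every number in $(0,\infty)$ is the 1-bounded entropy of a $\mathrm{II}_1$ factor.*
4. *There are infinitely many torsion-free hyperbolic groups whose factors are pairwise nonisomorphic and have trivial fundamental group.*

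**Theorem C.** *There is a finitely generated sofic group $\Gamma$ such that $L(\Gamma)\cong L(F_2)$ and $\beta_p^{(2)}(\Gamma)=0$ for all $p\geq0$.*

Since $h(L(F_2))=\infty$, such a group cannot be finitely presented, by [S2]. Theorem C shows that finite presentation cannot be weakened to finite generation in that result.

Corollary B suggests that $h(L(\pi_1Y))=\mathrm{vol}(Y)/6\pi$ for hyperbolic 3-manifolds $Y$. We do not prove this.

**Methods and credit.** Both theorems use trace-preserving flows. These go back to Voiculescu [V2] and Shlyakhtenko [S1]. The idea of driving a flow by conjugates of the logarithm of a Haar unitary, in order to move a chosen word, is from [O].

For Theorem A, we run these flows on matrices. They show that the approximate solutions of $w(a)=y$ have the same volume, on the exponential scale, for *every* microstate $y$, however atypical. Each small cluster of solutions carries a fraction about $\Delta(J)^{-N^2}$ of this volume. The proof of the latter fact sharpens Jung's iterated covering method [J3].

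For Theorem C, we extend the flows to groups with torsion and combine them with the standard virtually free approximations of the lamplighter group.

## 2. Conventions

Inclusions and isomorphisms of algebras preserve traces. The *law* of a family of operators is its collection of $*$-moments, with the topology of pointwise convergence. For a neighbourhood $\mathcal O$ of a law, $\Omega_N(\mathcal O)$ is the set of families of $N\times N$ contractions with law in $\mathcal O$.

For a countable generating family of contractions in $P$,
$$h(P)=\sup_{I,\varepsilon}\ \inf_{\mathcal O}\ \limsup_{N}N^{-2}\log \operatorname{cov}^{\rm orb}_{I,\varepsilon}\Omega_N(\mathcal O).$$
Here $I$ runs over finite sets of coordinates. The covering number uses the normalized $\|\cdot\|_2$ on those coordinates, modulo simultaneous unitary conjugation. The value is independent of the generating family [H, Appendix A], [HJNS, §2].

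For a finite tuple, Jung's formula [J1] uses ordinary covering numbers:
$$\delta_0=\limsup_{\varepsilon\to0}\frac1{|\log\varepsilon|}\inf_{\mathcal O}\limsup_N N^{-2}\log\operatorname{cov}_\varepsilon\Omega_N(\mathcal O).$$
It depends only on the $*$-algebra generated [V1]. In both formulas we may require the microstates of unitary generators to be unitary, since approximate unitaries are $\|\cdot\|_2$-close to unitaries.

We use two facts about $h$. It vanishes on embeddable algebras with diffuse centre [H]. For $\mathrm{II}_1$ factors, [HJK, Proposition 1.3] gives
$$h(M^t)=t^{-2}h(M).\tag{2.1}$$

We also use Voiculescu's asymptotic freeness theorem [V1]. It says that a bounded deterministic family converging in law, together with independent Haar unitary and GUE matrices, converges in probability to the free product law. Spaces of laws are metrizable. So a statement that holds eventually along every sequence with $N\to\infty$ converging to a given law holds throughout $\Omega_N(\mathcal O)$, for some $\mathcal O$ and all large $N$.

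## 3. Flows

Let $G$ be finitely generated, with finite subgroups $D_1,\dots,D_r$. Put
$$G[D_1,\dots,D_r]=\langle G,c_1,\dots,c_r\mid [c_l,D_l]=1\rangle .$$
This group is $F(V)\rtimes G$, where $V=\bigsqcup_lG/D_l$ has base points $v_l$.

Let $s_l$ be a bounded self-adjoint generator of $W^*(c_l)$, and put $s_{gv_l}=gs_lg^{-1}$. The family $(s_v)_{v\in V}$ is free. For $\xi\in\mathbb R[V]$ write $s(\xi)=\sum_v\xi(v)s_v$.

**Lemma 3.1.** *Let $\zeta:G\to\mathbb R[V]$ satisfy $\zeta(gh)=\zeta(g)+g\zeta(h)$ and vanish on each $D_l$. There are automorphisms $\alpha_t$ of $L(G[D_1,\dots,D_r])$, fixing each $c_l$, with $\alpha_0=\mathrm{id}$ and*
$$\frac d{dt}\alpha_t(g)=i\,\alpha_t\big(s(\zeta(g))\big)\,\alpha_t(g)\qquad(g\in G).$$
*If $s_l=\arg c_l\in(-\pi,\pi]$ for all $l$, then*
$$\|\alpha_1(g)-g\|_2\le2\|\zeta(g)\|_2,\qquad \|\alpha_1(g)-c_lg\|_2\le2\|\zeta(g)-v_l\|_2.\tag{3.1}$$

*Proof.* Let $\mathcal N$ be the algebra generated by the $s_v$. It is a free algebra. On the algebraic crossed product $\mathcal N\rtimes G$ put
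$$\partial g=i\,s(\zeta(g))g,\qquad \partial s_{gv_l}=i[s(\zeta(g)),s_{gv_l}].$$
The hypotheses on $\zeta$ make this a well-defined $*$-derivation.

We claim that $\tau\circ\partial=0$. Since $\partial(\mathcal Ng)\subset\mathcal Ng$, it suffices to check this on $\mathcal N$. On any given element of $\mathcal N$, $\partial$ is a finite linear combination of derivations that send one $s_v$ to $i[s_{v'},s_v]$ and kill the other generators. Each of these is the derivative of the substitution $s_v\mapsto e^{its_{v'}}s_ve^{-its_{v'}}$. That substitution preserves freeness, and hence the trace. The claim follows.

Choose generators $g_j$ of $G$. Write $s(\zeta(g_j))=X_j(g,s)$, where $X_j(a,s)$ is a real linear combination of terms $u(a)s_lu(a)^*$ with $u$ a word. The polynomial differential equation
$$\dot a_j=iX_j(a,s)a_j,\qquad a_j(0)=g_j,$$
has a global, unitary, real-analytic solution. For a $*$-polynomial $f$ and $k\ge1$, the $k$th derivative of $\tau(f(a(t),s))$ at $0$ is $\tau(\partial^kf(g,s))=0$. Hence the law of $(a(t),s)$ is constant.

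This defines endomorphisms $\alpha_t$. By uniqueness of solutions they form a one-parameter group, whose derivative on $\mathcal N\rtimes G$ is $\partial$.

If $s_l=\arg c_l$, the $s_v$ are orthogonal and have $\|\cdot\|_2$-norm $\pi/\sqrt3<2$. Differentiating $\alpha_t(g)$ and $e^{-its_l}\alpha_t(g)$ gives (3.1). ∎

## 4. The volume of the solution set

In Sections 4 and 5 we assume $m=n$, so $J$ is injective. Fix a countable generating family $\mathbf p$ of contractions in $P$ that includes the basis $\mathbf y=(w_1,\dots,w_n)$ of $H$. For a microstate $p$ of $\mathbf p$, the corresponding subtuple is denoted by $y$. Operations on tuples are coordinatewise.

### Geometry

Let $\mathbb U_N=U(N)^n$, with Haar probability measure $\mu$. Let $V_N=(M_N^{\rm sa})^n$, with norm $\|X\|_2^2=\sum_j\operatorname{tr}X_j^2$. The associated geodesic distance is $d(a,b)=\|\arg(ab^{-1})\|_2$. It satisfies
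$$\|a-b\|_2\le d(a,b)\le\tfrac\pi2\|a-b\|_2 .$$

Normalize Lebesgue measure on $V_N$ so that $X\mapsto e^{iX}$ has Jacobian $1$ at $0$. This map is 1-Lipschitz and does not increase measure. On $\{\|X\|_\infty\le r\}$, for $r\le1$, it is injective and has Jacobian at least $e^{-rnN^2}$. These facts hold because the singular values of its differential are $|\sin\theta/\theta|$, where $2\theta$ is a difference of eigenvalues.

Let $v_N(r)=r^{nN^2}v_N(1)$ be the volume of the ball of radius $r$ in $V_N$. Put
$$\mathcal B_N(r)=\{X:\|X\|_2\le r,\ \|X\|_\infty\le3r\}.$$
A uniform point of the Euclidean ball is a GUE tuple times a scalar that concentrates. Therefore $\mathcal B_N(r)$ has volume at least $v_N(r)/2$ for large $N$. A uniform point of $\mathcal B_N(r)$ converges in probability to a free semicircular family, and asymptotic freeness applies to it.

The letter $O$ denotes an open neighbourhood of the law of $n$ free Haar unitaries. Define
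$$\operatorname{Sol}(y,\gamma,O)=\{a\in\mathbb U_N:\ \operatorname{law}(a)\in O,\ d(w(a),y)\le\gamma\}.$$

### Flows on matrices

For $B\in M_n(\mathbb R[F])$ and a unitary tuple $a$, put
$$(B(a)X)_k=\sum_{j,g}B_{kj}(g)\,g(a)X_jg(a)^*.$$
The map $B\mapsto B(a)$ is a $*$-homomorphism. By the Leibniz rule, $\dot a=iXa$ implies $\frac d{dt}w(a)=i(J(a)X)w(a)$.

Let $\Phi^B_t(a,S)$ be the solution of $\dot a=i(B(a)S)a$ starting at $a$. Euler's scheme approximates it in operator norm by $*$-polynomials in $(a,S)$. The approximation is uniform over all algebras, all $t\in[0,1]$ and all $\|S\|_\infty\le\pi$. Hence $\Phi^B_t$ respects convergence in law, jointly with any other variables.

Apply Lemma 3.1 with $G=F$, trivial subgroups $D_l$, and $\zeta(x_j)=\sum_lB_{jl}v_l$. It gives:

> **(F)** Let $a$ be a free Haar tuple. Let $S$ be a free family of self-adjoint elements with nonatomic distributions, free from $a$. Then $(\Phi^B_t(a,S),S)$ has the same law as $(a,S)$.

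For $U\in\mathbb U_N$ write $T_U(a)=\Phi_1^B(a,\arg U)$. Each $T_U$ is a diffeomorphism of $\mathbb U_N$. Call the pair $(a,U)$ *$\beta$-good* if
$$d\big(w(T_Ua),\,Uw(a)\big)<\beta\qquad\text{and}\qquad|\log\operatorname{Jac}T_U(a)|<\beta N^2.$$

**Lemma 4.1.** *For each $\beta>0$ there is a $B$ such that any sequence $(a,U)$ converging in law to $2n$ free Haar unitaries is eventually $\beta$-good.*

*Proof.* An injective element of $M_n(L(F))$ has dense range. So we can choose $B\in M_n(\mathbb R[F])$ with $\|JB-1\|_2$ arbitrarily small. We have $\zeta(w_k)=\sum_l(JB)_{kl}v_l$. By (3.1), we can therefore arrange that $\|w(T_Ua)-Uw(a)\|_2<\beta/2$ in the limit. The pair $(a,\arg U)$ converges in law because Haar measure has no atom at $-1$. This proves the first condition.

The logarithm of the Jacobian is the time integral of the divergence. In a right-invariant frame, the divergence is the trace of the map
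$$Y\mapsto\tfrac{d}{d\epsilon}\big|_{\epsilon=0}B(e^{i\epsilon Y}a)S.$$
The entries of this map are fixed linear combinations of maps $Y_j\mapsto i[gY_jg^*,g'S_lg'^*]$, where $g,g'$ are words in $a$. The map $Y\mapsto A_1YA_2$ has trace $N^2\operatorname{tr}A_1\operatorname{tr}A_2$. Thus $N^{-2}$ times the divergence is a fixed linear combination of products $\operatorname{tr}(g(a))\operatorname{tr}(g'(a)S_l)$.

By (F), at every time the limit of $S_l=\arg U_l$ is centred and free from the limit of $a(t)$. So these products tend to zero. Dominated convergence proves the second condition. ∎

**Proposition 4.2.** *For all $\gamma,\eta>0$ there is an $O$ such that, for large $N$ and all $y\in\mathbb U_N$,*
$$\mu(\operatorname{Sol}(y,\gamma,O))\le e^{\eta N^2}v_N(\gamma).$$

*Proof.* Fix $\beta>0$. By Lemma 4.1 and asymptotic freeness, there is an $O$ with the following property. For large $N$ and each $a$ with law in $O$, the pair $(a,U)$ is $\beta$-good for at least half of all $U$.

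The map $(a,U)\mapsto(T_Ua,U)$ is injective. It sends the good pairs with $a\in\operatorname{Sol}(y,\gamma,O)$ into
$$\{(a',U):d(w(a'),Uy)\le\gamma+\beta\}.$$
Integrating first over $U$ shows that this set has measure at most $v_N(\gamma+\beta)$. Hence
$$\mu(\operatorname{Sol}(y,\gamma,O))\le2e^{\beta N^2}v_N(\gamma+\beta).$$
Take $\beta$ small. ∎

The matching lower bound holds over every microstate of $P$, and the solutions it produces are microstates of the amalgamated free product.

**Proposition 4.3.** *Let $\eta>0$, and let $\mathcal O$ be an open neighbourhood of the law of $(\mathbf p,x)$ in $M$. For every sufficiently small $\gamma$ and every $O$, there is a neighbourhood $\mathcal O'$ of the law of $\mathbf p$ such that, for large $N$ and all $p\in\Omega_N(\mathcal O')$,*
$$\mu\{a\in\operatorname{Sol}(y,\gamma,O):(p,a)\in\Omega_N(\mathcal O)\}\ge e^{-\eta N^2}v_N(\gamma).$$

*Proof.* Let $0<\beta<\gamma/2$ and take $B$ from Lemma 4.1. Consider any sequence of microstates $p$ converging in law to $\mathbf p$. Choose independently a Haar tuple $a$ and a uniform point $X\in\mathcal B_N(\gamma-\beta)$. Put
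$$U=e^{iX}y\,w(a)^{-1},\qquad a'=T_U(a).$$

*Step 1: the limit.* The family $(p,X,a,U,a')$ converges in probability to a family $(\mathbf p,\mathbf X,\mathbf a,\mathbf U,\mathbf a')$ in $P*W^*(\mathbf X)*W^*(\mathbf a)$, given by the same formulas.

Suppose a free Haar tuple is free from an algebra, and we multiply its entries by unitaries from that algebra. The result is again a free Haar tuple free from that algebra. Applying this to $\mathbf y$ and $W^*(\mathbf X,\mathbf a)$ shows that $(\mathbf a,\mathbf U)$ consists of $2n$ free Haar unitaries.

So $(a,U)$ is $\beta$-good with probability tending to one. On that event $d(w(a'),y)\le\gamma$. By (F), $\mathbf a'$ is a free Haar tuple.

*Step 2: the law of $(\mathbf p,\mathbf a')$.* Let $\mathcal Q=W^*(\mathbf y,\mathbf X,\mathbf a)$. Assign degrees in $F$ to monomials by
$$\deg\mathbf a_j=x_j,\qquad\deg\mathbf y_k=w_k,\qquad\deg\mathbf X_k=1.$$
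A monomial of nontrivial degree has trace zero. Indeed, $\mathcal Q$ is the crossed product of the algebra generated by the conjugates of $\mathbf X$ by the free group on $(\mathbf y,\mathbf a)$.

Let $\mathcal Q_g$ be the $\sigma$-weakly closed span of the monomials of degree $g$. These spaces are mutually orthogonal, and they satisfy $\mathcal Q_g\mathcal Q_{g'}\subset\mathcal Q_{gg'}$ and $\mathcal Q_g^*=\mathcal Q_{g^{-1}}$.

The von Neumann algebra $\mathcal Q_1$ contains $\mathbf U$, and hence $\arg\mathbf U$. Euler's scheme then gives $\mathbf a'_j\in\mathcal Q_{x_j}$. Words in $\mathbf y$ have degrees in $H$, so
$$E_{W^*(\mathbf y)}(g(\mathbf a'))=0\qquad(g\in F\setminus H).$$
The algebras $P$ and $\mathcal Q$ are free with amalgamation over $W^*(\mathbf y)=L(H)$. Therefore
$$\tau\big(f_0\,g_1(\mathbf a')f_1\cdots g_r(\mathbf a')f_r\big)=0\tag{4.1}$$
whenever $r\ge1$, $g_i\notin H$, $f_i\in P$, and $E_{L(H)}f_i=0$ for $0<i<r$.

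Now take any sequence $\gamma\to0$, with any admissible $\beta$ and $B$, and pass to an ultraproduct. There $\mathbf a'$ is a free Haar tuple, $w(\mathbf a')=\mathbf y$, and (4.1) still holds. These properties say that $P$ and $W^*(\mathbf a')\cong L(F)$ are free with amalgamation over $L(H)$. Hence, for all small $\gamma$, the law of $(\mathbf p,\mathbf a')$ lies in $\mathcal O$, whatever $\beta$ and $B$ were chosen.

*Step 3: volume.* Let $Z$ be the set in the statement. By Steps 1 and 2, the event that $(a,U)$ is good and $a'\in Z$ has probability tending to one.

The density of $(a,U)$ with respect to $\mu\times\mu$ is at most $2e^{3\gamma nN^2}/v_N(\gamma-\beta)$. On good pairs, passing to $(a',U)$ increases the density by a factor of at most $e^{\beta N^2}$. So for large $N$,
$$\tfrac12\le\frac{2e^{(3\gamma n+\beta)N^2}}{v_N(\gamma-\beta)}\,\mu(Z).$$
Take $3\gamma n<\eta/2$, and then $\beta$ small. ∎

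## 5. Counting solutions

Let $\nu$ be the spectral measure of $|J|$ for $\mathrm{Tr}\otimes\tau$. It has no atom at $0$. Since $J$ is an integral matrix over a free group, Lück's determinant bound [L, Theorem 13.3] gives
$$\ell:=\log\Delta(J)=\int\log\lambda\,d\nu(\lambda)\ge0,\qquad\text{and so}\qquad\int|\log\lambda|\,d\nu<\infty.\tag{5.1}$$

For $a\in\mathbb U_N$, let $\nu_a$ give mass $N^{-2}$ to each singular value of $J(a)$ on $V_N$. These measures have uniformly bounded supports. Conjugation by $g(a)$ has trace $N^2|\operatorname{tr}g(a)|^2$. Comparing moments shows that $\nu_a\to\nu$ weakly, uniformly in $N$, as the law of $a$ tends to the free Haar law.

Below, $C$ denotes constants independent of $N$, of the matrices, and of the small radii. Balls and separation in $\mathbb U_N$ refer to $d$.

**Lemma 5.1.** *Let $0<r<1/2$ and $a_0,y\in\mathbb U_N$. The set*
$$\{X\in V_N:\|X\|_2\le r,\ d(w(e^{iX}a_0),y)\le\gamma\}$$
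*is covered by at most $\exp(Cr\log(1/r)N^2)$ sets of the form*
$$\{X:\|J(a_0)X-Y\|_2\le\gamma+Cr^{3/2}\},\qquad Y\in V_N.$$

*Proof.* Taylor's formula and Hölder's inequality give
$$w(e^{iX}a_0)w(a_0)^{-1}=1+iJ(a_0)X+Z,\qquad\|Z_k\|_1\le Cr^2,\quad\|Z_k\|_2\le Cr.$$
Split $Z_k$ according to whether its singular values exceed $r$. The small part has $\|\cdot\|_2$-norm at most $Cr^{3/2}$. The large part has rank at most $j=\min(N,\lfloor CrN\rfloor)$.

A matrix of rank at most $j$ is the product of an $N\times j$ isometry and a $j\times N$ matrix. Take volumetric nets for the first factor in operator norm and for the second in Hilbert–Schmidt norm. This gives an $r^{3/2}$-net for the large parts with at most $(C/\sqrt r)^{4jN}$ points.

Since $\|1+iJ(a_0)X+Z-yw(a_0)^{-1}\|_2\le\gamma$, the vector $J(a_0)X$ is within $\gamma+Cr^{3/2}$ of a list of the asserted size. Project that list orthogonally onto $V_N$. ∎

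**Lemma 5.2.** *Let $0<\theta\le1/4$. There is a function $\omega_\theta(\varepsilon)$, tending to $0$ with $\varepsilon$, such that the following holds for all small $\varepsilon$. For each $\gamma>0$ there is an $O$ such that, for every $O'\subset O$, all $N,y$, and all $a_0\in\operatorname{Sol}:=\operatorname{Sol}(y,\gamma,O')$, the set $\operatorname{Sol}\cap\operatorname{Ball}(a_0,\varepsilon)$ is covered by $e^{\omega_\theta(\varepsilon)N^2}$ balls of radius $\gamma^{1/(1+2\theta)}$ centred in $\operatorname{Sol}$.*

*Proof.* Consider the finitely many radii $r=2^{-j}\varepsilon$ with $j\ge0$ and $r^{1+2\theta}\ge\gamma$. Choose $O$ so that $\nu_a([0,r^\theta])\le\nu([0,r^\theta])+r$ for each of them, whenever the law of $a$ lies in $O$.

Take a ball of such a radius $r$ centred at $a\in\operatorname{Sol}$, and apply Lemma 5.1. Let $\Pi$ be the spectral projection of $|J(a)|$ for $[0,r^\theta]$. Two points $X,X'$ in the same covering set satisfy
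$$\|(1-\Pi)(X-X')\|_2\le2r^{-\theta}(\gamma+Cr^{3/2})\le Cr^{1+\theta}\le r/4,$$
provided $\varepsilon$ is small. The ball of radius $r$ in $\Pi V_N$ splits into at most $17^{\operatorname{rank}\Pi}$ sets of diameter at most $r/4$.

The solutions in our ball therefore split into at most
$$\exp\Big(CN^2\big(r\log(1/r)+\nu([0,r^\theta])\big)\Big)$$
sets of diameter at most $r/2$. Choose a centre in each nonempty set and repeat at the next radius. The total exponent, divided by $N^2$, is at most
$$\omega_\theta(\varepsilon)=C\sum_{r=2^{-j}\varepsilon,\ j\ge0}\big(r\log(1/r)+\nu([0,r^\theta])\big).$$
The sum of the second terms is at most $\int_{[0,\varepsilon^\theta]}(1+\theta^{-1}|\log_2\lambda|)\,d\nu$. It tends to zero by (5.1). ∎

**Lemma 5.3.** *For each $\eta>0$ there is an $\varepsilon>0$ with the following property. For every small $\gamma$ there is an $O$ such that, for all $N,y$ and all $a_0\in\operatorname{Sol}(y,\gamma,O)$,*
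$$\mu\big(\operatorname{Sol}(y,\gamma,O)\cap\operatorname{Ball}(a_0,\varepsilon)\big)\le e^{(-\ell+\eta)N^2}v_N(\gamma).$$

*Proof.* Use Lemma 5.2 with $\theta=1/8$ and $\omega_\theta(\varepsilon)<\eta/2$. It remains to estimate the solutions in a ball of radius $r=\gamma^{4/5}$ about a solution $a$.

Let $\sigma=\gamma^{2/5}$. Obtain $J_\sigma$ from $J(a)$ by raising all singular values below $\sigma$ to $\sigma$. After shrinking $O$,
$$N^{-2}\log|\det J_\sigma|=\int\log\max(\lambda,\sigma)\,d\nu_a\ge\ell-\gamma.$$
We have $\|J_\sigma-J(a)\|\le\sigma$ and $\sigma r=r^{3/2}=\gamma^{6/5}$. So Lemma 5.1 covers the relevant $X$ by ellipsoids
$$\|J_\sigma X-Y\|_2\le\gamma(1+C\gamma^{1/5}).$$
Their total volume is at most
$$v_N(\gamma)\exp\big(N^2(-\ell+\gamma+C\gamma^{1/5}+Cr\log(1/r))\big).$$
For small $\gamma$, the error terms add up to less than $\eta/2$. ∎

**Lemma 5.4.** *Let $\eta,\varepsilon>0$. For every small $\gamma$ and every $O$, there is an $O_1$ such that, for large $N$ and all $a_0$ with law in $O_1$,*
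$$\mu\big(\operatorname{Sol}(w(a_0),\gamma,O)\cap\operatorname{Ball}(a_0,\varepsilon)\big)\ge e^{(-\ell-\eta)N^2}v_N(\gamma).$$

*Proof.* Fix an interval $[0,R]$ containing the supports of $\nu$ and of all $\nu_a$. Approximate a function slightly smaller than $(\lambda^2+\sigma^2)^{-1/2}$, with $\sigma$ small. This gives a real polynomial $f$ with
$$f(\lambda^2)>0\ \text{ and }\ \lambda f(\lambda^2)\le1\ \text{ on }[0,R],\qquad\int\log f(\lambda^2)\,d\nu>-\ell-\eta/2.$$
Put $B=f(J^*J)$. Constants may now depend on $B$. For all $a$ we have $\|J(a)B(a)\|\le1$ and $\|B(a)^{\pm1}\|\le C$. For small $O_1$ we have $\det B(a_0)\ge e^{(-\ell-\eta/2)N^2}$.

For $S\in\mathcal B_N(\gamma)$ put $a_S(t)=\Phi^B_t(a_0,S)$. Then
$$\|a_S(t)-a_0\|_\infty\le C\gamma,\qquad d(w(a_S(1)),w(a_0))\le\gamma.$$
By (F) and asymptotic freeness, we can choose $O_1$ so that, for large $N$, the law of $a_S(1)$ lies in $O$ for at least half of all $S$. These $S$ give points of the set in the statement.

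It remains to bound the volume of their image. Gronwall's inequality gives $\|a_S(t)-a_{S'}(t)\|_2\le C\|S-S'\|_2$. The vector field is polynomial in $a$ and linear in $S$, and $\|S'\|_\infty\le3\gamma$. Subtracting the two differential equations therefore gives
$$\|a_S(1)-a_{S'}(1)-i(B(a_0)(S-S'))a_0\|_2\le C\gamma\|S-S'\|_2.$$
Write $a_S(1)=e^{iY(S)}a_0$. The power series of the logarithm gives $\|Y(S)\|_\infty\le C\gamma$ and
$$\|Y(S)-Y(S')-B(a_0)(S-S')\|_2\le C\gamma\|S-S'\|_2.$$
So for small $\gamma$, the map $S\mapsto a_S(1)$ is injective, with Jacobian at least $e^{-C\gamma N^2}\det B(a_0)$. The selected $S$ have volume at least $v_N(\gamma)/4$, and the bound follows. ∎

**Proposition 5.5.** *Let $\eta>0$.*

(a) *For each $\varepsilon>0$ there are $\gamma_1>0$ and $O_1$ such that, for large $N$ and all $y$, every $\varepsilon$-separated subset of $\operatorname{Sol}(y,\gamma_1,O_1)$ has at most $e^{(\ell+3\eta)N^2}$ points.*

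(b) *There is an $\varepsilon>0$ with the following property. For each neighbourhood $\mathcal O$ of the law of $(\mathbf p,x)$, there is a neighbourhood $\mathcal O'$ of the law of $\mathbf p$ such that, for large $N$ and every $p\in\Omega_N(\mathcal O')$, the fibre $\{a:(p,a)\in\Omega_N(\mathcal O)\}$ has an $\varepsilon$-separated subset with at least $e^{(\ell-2\eta)N^2}$ points.*

*Proof.* (a) Take $\gamma$ small enough for Lemma 5.4 with radius $\varepsilon/3$. Put $\gamma_1=\eta\gamma/n$, so that $v_N(\gamma+\gamma_1)\le e^{\eta N^2}v_N(\gamma)$. Take $O$ from Proposition 4.2 for $\gamma+\gamma_1$, and then $O_1$ from Lemma 5.4.

The sets that Lemma 5.4 attaches to the separated points are disjoint subsets of $\operatorname{Sol}(y,\gamma+\gamma_1,O)$. Each has measure at least $e^{(-\ell-\eta)N^2}v_N(\gamma)$. Their total measure is at most $e^{2\eta N^2}v_N(\gamma)$.

(b) Take $\varepsilon$ from Lemma 5.3. Given $\mathcal O$, choose $\gamma$ small enough for that lemma and for Proposition 4.3. Take $O$ from the lemma, and then $\mathcal O'$ from the proposition. The set in Proposition 4.3 is covered by the $\varepsilon$-balls about a maximal $\varepsilon$-separated subset. Divide its volume by the bound of Lemma 5.3. ∎

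## 6. Proofs of Theorem A and Corollary B

### The entropy formula

Let $m=n$. Proposition 5.5(b) produces microstates for $M$, so $M$ is embeddable. Let $I$ be a finite set of coordinates of $\mathbf p$ that includes those of $\mathbf y$. Covering numbers for $M$ use $I$ together with the coordinates $x$.

*Upper bound.* Given $\eta$ and $\varepsilon$, take $\gamma_1$ and $O_1$ from Proposition 5.5(a). Let $\delta<\min(\varepsilon,\gamma_1/4)$. Given a neighbourhood $\mathcal O'$ of the law of $\mathbf p$, define $\mathcal O$ by the conditions
$$\operatorname{law}(p)\in\mathcal O',\qquad\operatorname{law}(a)\in O_1,\qquad\|w(a)-y\|_2<\delta.$$
Take an orbital $\delta$-net $(p^i)$ for $\Omega_N(\mathcal O')$. After conjugation, any $(p,a)\in\Omega_N(\mathcal O)$ has $p$ within $\delta$ of some $p^i$. Then $a\in\operatorname{Sol}(y^i,\gamma_1,O_1)$. Hence
$$\operatorname{cov}^{\rm orb}_{4\varepsilon}\Omega_N(\mathcal O)\le e^{(\ell+3\eta)N^2}\operatorname{cov}^{\rm orb}_{\delta}\Omega_N(\mathcal O').$$
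This gives $h(M)\le h(P)+\ell$.

*Lower bound.* Given $\eta$, take $\varepsilon$ from Proposition 5.5(b). We need a standard estimate on approximate commutants. If $\delta$ is small and the spectral measure of $y_1$ is close enough to Haar measure, then
$$\mathcal Z=\{W\in U(N):\|[W,y_1]\|_2\le\delta\}$$
is covered by $e^{\eta N^2}$ sets of $\|\cdot\|_2$-diameter at most $\varepsilon/(8\sqrt n)$.

To see this, cut the circle into $r$ equal arcs. The matrices that are block diagonal for the corresponding spectral projections of $y_1$ form a space of real dimension at most $3N^2/r$. In an eigenbasis of $y_1$, the entries of $W$ joining eigenvalues at distance at least $\sqrt\delta$ have total norm at most $\sqrt\delta$. The other off-block entries lie in a fraction at most $Cr\sqrt\delta$ of the rows. So $W$ is close to a block diagonal contraction. Take $r$ large, then $\delta$ small, and use a volumetric net.

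Assume also that $\delta<\varepsilon/16$. Given $\mathcal O$, take $\mathcal O'$ from Proposition 5.5(b), small enough for the preceding estimate. Choose a maximal orbitally $\delta$-separated family $(p^i)$ in $\Omega_N(\mathcal O')$. Over each $p^i$ choose the separated set given by that proposition.

Suppose that two of the resulting pairs $(p^i,a)$ and $(p^j,a')$ are at orbital distance less than $\delta$. Then $i=j$, and $\|a'-WaW^*\|_2<\delta$ for some $W\in\mathcal Z$. For fixed $(p^i,a)$, each piece of $\mathcal Z$ accounts for at most one $a'$. Indeed, two such points would be at $\|\cdot\|_2$-distance at most $2\delta+\varepsilon/4<2\varepsilon/\pi$. Therefore
$$\operatorname{cov}^{\rm orb}_{\delta/3}\Omega_N(\mathcal O)\ge e^{(\ell-3\eta)N^2}\operatorname{cov}^{\rm orb}_\delta\Omega_N(\mathcal O').$$
This gives $h(M)\ge h(P)+\ell$ and proves Theorem A(3). Both inequalities hold for all large $N$, so no regularity assumption on $P$ is needed.

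### Embeddability and dimension

For the dimension formula, algebraic invariance lets us take $X=\mathbf p$ to be a finite tuple of contractions containing $\mathbf y$.

Suppose first that $m=n$. By Proposition 5.5(b), every sufficiently accurate microstate of $\mathbf p$ extends. Hence $\delta_0(\mathbf p,x)\ge\delta_0(\mathbf p)$.

Conversely, cover $\mathbb U_N$ at a fixed small scale and apply Lemma 5.2. For suitable $O$, the set $\operatorname{Sol}(y,\gamma,O)$ is covered by $e^{C_\theta N^2}$ balls of radius $\rho=\gamma^{1/(1+2\theta)}$, with $C_\theta$ independent of $\gamma$. The argument for the upper bound above, without conjugation, gives
$$\operatorname{cov}_{4\rho}\Omega_N(\mathcal O)\le e^{C_\theta N^2}\operatorname{cov}_{\gamma/4}\Omega_N(\mathcal O').$$
So $\delta_0(\mathbf p,x)\le(1+2\theta)\delta_0(\mathbf p)$. Let $\theta\to0$.

Now let $m<n$. By linear algebra over the division ring, we can append $n-m$ of the letters $x_j$ to $w$ so that the Jacobian has rank $n$. By the chain rule, these $n$ words generate a subgroup $H'$ of rank $n$, so they form a basis of it. Thus
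$$M=\big(P*L(F_{n-m})\big)*_{L(H')}L(F).$$
Adjoining $n-m$ free Haar unitaries preserves embeddability and adds $n-m$ to $\delta_0$ [V1]. The square case now proves (1) and (2). ∎

### Proof of Corollary B

(1) For $F_r\times\mathbb Z$, both sides vanish. A finite classifying space for $G=K*_HF_n$ is obtained from one for $K$ by attaching $n$ one-cells and $n$ two-cells. The relative $L^2$-chain complex has the single differential $J$, from degree two to degree one.

The induction and sum formulas [L, Theorems 3.14 and 3.35] show that $G$ is $L^2$-acyclic and of determinant class, with
$$-\rho^{(2)}(G)=-\rho^{(2)}(K)+\log\Delta(J).$$
The choice of finite classifying space is immaterial, since these groups have trivial Whitehead group [W]. Now use Theorem A and induction.

(2) Let $x$ be the stable letter of $G=F_5\rtimes_\varphi\mathbb Z$. Put $u=u_0$ and $u_j=x^jux^{-j}$. The subgroup $K=\langle p,z,x\rangle$ equals $F(p,z)\times\langle p^{-1}x\rangle$, and $x,z$ are free in it. We have
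$$G=\langle K,u\mid u_0u_1u_3=z\rangle=K*_HF(x,u),\qquad H=\langle x,w\rangle,\quad w=u_0u_1u_3.$$
The Jacobian is triangular, with diagonal entries $1$ and
$$\partial w/\partial u=1+ux+(ux)^2x.$$
The elements $ux$ and $(ux)^2x$ form a basis of $F(x,u)$. For free generators $g,g'$, the operator $1+g+g'$ is injective and has determinant $2/\sqrt3$ [BA]. So $h(L(G))=\frac12\log\frac43$.

The subgroup $F_5\rtimes_{\varphi^k}\mathbb Z$ is the amalgam of the corresponding index-$k$ subgroups of $K$, $H$ and $F(x,u)$. The first of these is again $F_2\times\mathbb Z$. For the other two, use the bases $(x^k,x^jwx^{-j})$ and $(x^k,u_j)$, where $0\le j<k$. The Jacobian is block triangular, with blocks $1$ and the restriction of $\partial w/\partial u$ to the index-$k$ subgroup. Restriction multiplies $\log\Delta$ by $k$ [L, Theorem 3.14]. This proves the formula.

The characteristic polynomial of $\varphi$ on $\mathbb Z^5$ has the factor $\lambda^3+\lambda+1$, which has a root in $(-1,0)$. So $\varphi$ has infinite order in $\mathrm{Out}(F_5)$, and the groups are ICC. Their factors have trivial fundamental group by (2.1).

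(3) Amplify one of these factors and use (2.1).

(4) Let $K$ be the fundamental group of a closed hyperbolic 3-manifold. It is finitely presented and residually finite, with $\beta_1^{(2)}(K)=0$. Hence $0\le h(L(K))<\infty$ by [S2].

By [Ka], $K$ has a malnormal quasiconvex free subgroup $H$ of rank two. Embed $H\cong F_2$ in $F_2$ by the $j$th power of the endomorphism $(x,u)\mapsto(x,w)$, where $j\geq1$. The resulting amalgam is torsion-free, and it is hyperbolic by the combination theorem for quasiconvex subgroups that are malnormal on one side [KM]. By the chain rule and Theorem A, its factor has entropy $h(L(K))+\frac j2\log\frac43$. These numbers are distinct, finite and positive. ∎

## 7. Proof of Theorem C

We use two quoted results.

**(Q1)** [S3, Proposition 1.1] Let $N\subset M$ be tracial algebras with separable predual. Suppose that for every finite $Z\subset N$, $z\in M$ and $\varepsilon>0$, there is an automorphism $\beta$ of $M$ that moves each element of $Z$ by less than $\varepsilon$ in $\|\cdot\|_2$ and satisfies $\operatorname{dist}_2(z,\beta(N))<\varepsilon$. Then the inclusion is a pointwise $\|\cdot\|_2$-limit of isomorphisms $N\to M$.

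**(Q2)** For $R=\mathbb Z/2\times F_6$, we have $L(F_2*R)\cong L(F_2)$. Indeed, $L(F_2*R)$ is an interpolated free group factor by [DR], and all such factors are isomorphic by [O].

Call a family of homomorphisms $G\to G'$ *realizable* if the following holds. For every finite $Z\subset G$ and $\varepsilon>0$, there are a member $\iota$ of the family and an isomorphism $\Theta:L(G')\to L(G)$ with
$$\|\Theta(\iota(g))-g\|_2<\varepsilon\qquad(g\in Z).$$
Group isomorphisms are realizable, and so are compositions of realizable families. We will construct realizable surjections between virtually free groups whose first $L^2$-Betti numbers tend to zero.

### Adding and removing a generator

Let $D\le G$ be finite, and let $c$ be the new letter of $G[D]$. Say that a subgroup $\Sigma$ of the centralizer $C_G(D)$ *absorbs* $D$ if there are automorphisms $\beta_i$ of $L(G[D])$ and elements $w_i\in\Sigma$ such that
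$$\beta_i(g)\to g\quad(g\in G),\qquad\beta_i(w_i)\to c$$
in $\|\cdot\|_2$. Absorption has two consequences.

**(Add)** *The inclusion $G\to G[D]$ is realizable.* Every word in $G$ and $c$ is a limit of elements of $\beta_i(G)$, so (Q1) applies.

**(Remove)** *For any fixed $g_0\in C_G(D)$, the retractions $G[D]\to G$ given by $c\mapsto wg_0$, with $w\in\Sigma$, form a realizable family.* For $g_0=1$, take $\Theta=\beta_i\circ\Psi$. Here $\Psi:L(G)\to L(G[D])$ is an isomorphism that is close to the inclusion on $w_i$ and on a large finite subset of $G$. For general $g_0$, precompose the retraction with the automorphism $c\mapsto cg_0$.

The next lemma allows $D$ to have large index in $E$. This lets us trade a generator that commutes with a small finite group for generators that commute with a larger one.

**Lemma 7.1.** *Let $G=\Lambda*_E(E\times F_3)$, with $\Lambda$ finitely generated and $E$ finite. Let $D\le E$. Suppose that $u\in C_G(D)$ satisfies $uEu^{-1}\cap E=D$. Then $\langle F_3,u\rangle$ absorbs $D$.*

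*Proof. Step 1.* We first treat $G=F_3=\langle b_1,b_2,b_3\rangle$ and $D=1$, following [O]. Put $f_j=b_2^jb_3b_2^{-j}$ and $w=f_1b_1f_2b_1\cdots f_rb_1$. Then
$$T=\partial w/\partial b_1=\sum_{j=1}^rf_1b_1\cdots b_1f_j$$
is a sum of $r$ free Haar unitaries. By the free central limit theorem, $T/\sqrt r$ converges in law to a circular element, which has no kernel. So $\xi=T^*(TT^*+1)^{-1}$ satisfies $\|\xi\|_2\to0$ and $\|T\xi-1\|_2\to0$.

Approximate $\xi$ by an element of $\mathbb R[F_3]$. Apply Lemma 3.1 to the cocycle with this value at $b_1$ and value zero at $b_2,b_3$. By (3.1), $\alpha_1$ almost fixes the $b_j$ and sends $w$ close to $cw$. Follow it by the automorphism $c\mapsto cw^{-1}$. This proves absorption in this case.

Iterating (Remove), we obtain for every $r$ isomorphisms
$$L(F_3)\to L(F_3*\langle d_1,\dots,d_r\rangle)\tag{7.1}$$
that almost fix the $b_j$ and send suitable elements $w_1,\dots,w_r\in F_3$ arbitrarily close to the free generators $d_1,\dots,d_r$. For any groups $\Lambda'\supset E$ and $A$,
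$$L\big(\Lambda'*_E(E\times A)\big)=L(\Lambda')*_{L(E)}\big(L(E)\otimes L(A)\big).\tag{7.2}$$
So the isomorphisms (7.1) extend by the identity on $L(\Lambda')$.

Take $\Lambda'=\Lambda[D]$, and put $G^+=G[E,\dots,E]$, with letters $d_1,\dots,d_r$. We obtain isomorphisms
$$\Psi:L(G[D])\to L(G^+[D])$$
that fix $c$, almost fix any prescribed finite subset of $G$, and send each $w_j$ arbitrarily close to $d_j$.

*Step 2.* Put $W=ud_1ud_2\cdots ud_r$, and let $p_j=ud_1\cdots d_{j-1}u$ be the prefix preceding $d_j$. These elements centralize $D$. Define a cocycle $\zeta:G^+\to\mathbb R[G^+/D]$ by
$$\zeta|_G=0,\qquad\zeta(d_j)=\frac1r\sum_{eD\in E/D}ep_j^{-1}D.$$
It is well defined because each $\zeta(d_j)$ is $E$-invariant. We have
$$\zeta(W)=D+\frac1r\sum_{j=1}^r\ \sum_{eD\ne D}p_jep_j^{-1}D.$$

The cosets in the double sum are distinct. For fixed $j$ this is clear. A coincidence between indices $i<j$ would give $geg^{-1}\in E$ for some $e\in E\setminus D$, where $g=d_iu\cdots d_{j-1}u$. Since $ueu^{-1}\notin E$, this contradicts Britton's lemma. Hence
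$$\|\zeta(W)-D\|_2\le\sqrt{|E|/r}.$$

Apply Lemma 3.1, followed by the automorphism $c\mapsto cW^{-1}$. This gives an automorphism $\beta$ of $L(G^+[D])$ that fixes $G$ and satisfies $\|\beta(W)-c\|_2\le2\sqrt{|E|/r}$.

Choose $r$ large, and then $\Psi$ accurate. The automorphism $\Psi^{-1}\beta\Psi$ almost fixes the prescribed subset of $G$. It sends the element $uw_1\cdots uw_r\in\langle F_3,u\rangle$ close to $c$. ∎

### A chain of surjections

Let $Q_k=\langle q_1,\dots,q_k\rangle\cong(\mathbb Z/2)^k$, with $Q_0=1$. For $k\ge1$ define
$$G_k=\big\langle Q_k,\,t,\,z,\,b_1,\dots,b_6\ \big|\ tq_it^{-1}=q_{i+1}\ (i<k),\ \ [z,Q_{k-1}]=1,\ \ [b_j,Q_k]=1\big\rangle .$$
This is a multiple HNN extension of a finite group, so it is virtually free. Since $G_1=F_2*R$, (Q2) gives $L(G_1)\cong L(F_2)$.

**Proposition 7.2.** *There is a realizable family of surjections $G_k\to G_{k+1}$, each restricting to the inclusion $Q_k\subset Q_{k+1}$.*

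*Proof.* Write $t',z',b_j'$ for the stable letters of $G_{k+1}$. We first enlarge $G_k$ to $\widetilde G=G_k*_{Q_k}G_{k+1}$, and then remove the old stable letters.

*Step 1: add $q_{k+1}$ and the $b_j'$.* By (Add), the inclusions $F_6\subset F_6*F_2$ and $F_6*R\subset F_6*F_2*R$ are realizable. By (Q2), there is an isomorphism $L(F_6*F_2)\cong L(F_6*F_2*R)$ fixing $F_6$. Together these show that $F_6\subset F_6*R$ is realizable. By (7.2) with $E=Q_k$, so is the inclusion
$$G_k\subset A:=G_k*_{Q_k}(Q_k\times R),\qquad R=\langle q_{k+1}\rangle\times\langle b_1',\dots,b_6'\rangle.$$

*Step 2: add $z'$ and $t'$.* Apply Lemma 7.1 with $D=E=Q_k$ and $u=1$. By (Add), the inclusion $A\subset A[Q_k,Q_k]$ is realizable. Call its new letters $z'$ and $c$.

The group $A$ is a nonelementary virtually free group. A finite normal subgroup lies in every edge group of its HNN decomposition, and in particular in $Q_k$. Every nontrivial element of $Q_k$ leaves $Q_k$ under conjugation by some power of $t$. So $A$ has no nontrivial finite normal subgroup, and it is ICC.

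In the factor $L(A)$, any two trace-preserving embeddings of $L(Q_k)$ are unitarily conjugate. Choose a unitary $v\in L(A)$ with $vq_iv^*=q_{i+1}$ for $i\le k$. The unitary $vc$ satisfies the relations of $t'$. Substituting it for $t'$ in a Britton-reduced word containing $t'$ gives trace zero, by freeness with amalgamation over $L(Q_k)$.

Thus $t'\mapsto vc$ defines an isomorphism $L(\widetilde G)\cong L(A[Q_k,Q_k])$ fixing $A$ and $z'$. It follows that $G_k\subset\widetilde G$ is realizable.

*Step 3: remove the old letters.* Put $c_0=(t')^{-1}t$. Then $\widetilde G$ is obtained from $G_{k+1}$ by adjoining $c_0$ and $z$, which commute with $Q_{k-1}$, and $b_1,\dots,b_6$, which commute with $Q_k$.

Extend the notation by $q_j=(t')^{j-1}q_1(t')^{1-j}$ for $j\in\mathbb Z$. These elements are the standard generators of the right-angled Coxeter group in which $q_i$ and $q_j$ commute exactly when $|i-j|\le k$. Hence $q_0$ centralizes $Q_k$, the element $q_{-1}$ centralizes $Q_{k-1}$, and
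$$q_0Q_{k+1}q_0\cap Q_{k+1}=Q_k,\qquad q_{-1}Q_{k+1}q_{-1}\cap Q_{k+1}=Q_{k-1}.$$

Apply Lemma 7.1 and (Remove) to one letter at a time, in the order below. Each occurrence of $w$ is a separately chosen element of $\langle F_3,u\rangle$.

| Letter and its image | $D$ | $E$ | Basis of $F_3$ | $u$ |
|---|---|---|---|---|
| $b_j\mapsto wb_j'$ for $j=4,5,6$ | $Q_k$ | $Q_k$ | $b_1,b_2,b_3$ | $1$ |
| $c_0\mapsto w$ | $Q_{k-1}$ | $Q_k$ | $b_1,b_2,b_3$ | $z$ |
| $b_j\mapsto wb_j'$ for $j=1,2,3$ | $Q_k$ | $Q_{k+1}$ | $b_4',b_5',b_6'$ | $q_0$ |
| $z\mapsto wz'$ | $Q_{k-1}$ | $Q_{k+1}$ | $b_4',b_5',b_6'$ | $q_{-1}$ |

This gives a realizable family of retractions $\widetilde G\to G_{k+1}$. We check that each is surjective on $G_k$.

After the first two rows, the image of $G_k$ contains $q_1,b_1,b_2,b_3$ and $z$. It therefore contains the words $w$ used so far. Hence it contains $b_4',b_5',b_6'$, and also $t'$, because $t\mapsto t'w$.

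The last two rows fix the subgroup $\langle q_1,t',b_4',b_5',b_6'\rangle$ and use only words $w$ from it. So the final image also contains $b_1',b_2',b_3'$ and $z'$. It is all of $G_{k+1}$. ∎

### Passing to the limit

Let $\mathcal M=L(G_1)\cong L(F_2)$, and let $(m_j)$ be a $\|\cdot\|_2$-dense sequence in $\mathcal M$. We inductively choose surjections $G_k\to G_{k+1}$ from Proposition 7.2 and isomorphisms $\Theta_k:L(G_k)\to\mathcal M$, starting from $\Theta_1=\mathrm{id}$. Let $\pi_k:G_1\to G_k$ be the composite surjection, and put $\rho_k=\Theta_k\circ\pi_k$.

At stage $k$, choose $f_{j,k}\in\mathbb C[G_1]$ with $\|\rho_k(f_{j,k})-m_j\|_2<2^{-k}$ for $j\le k$. By realizability, we can choose the next stage so that
$$\|\rho_{k+1}(f)-\rho_k(f)\|_2<2^{-k}$$
whenever $f$ is one of the generators of $G_1$ or one of the $f_{j,l}$ with $l\le k$.

Then $\rho_k$ converges pointwise to a homomorphism $\rho:G_1\to U(\mathcal M)$. Its image generates $\mathcal M$, since $\|\rho(f_{j,k})-m_j\|_2<3\cdot2^{-k}$.

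Let $\Gamma=G_1/\bigcup_k\ker\pi_k$. The trace $\tau(\rho(g))=\lim_k\tau(\pi_k(g))$ is $1$ if $g$ is trivial in $\Gamma$, and $0$ otherwise. Hence
$$L(\Gamma)\cong\mathcal M\cong L(F_2).$$
The group $\Gamma$ is finitely generated. It is a limit of virtually free marked groups, so it is sofic. Each $Q_k$ embeds in it.

Finally, group homology commutes with direct limits:
$$H_p(\Gamma;L(\Gamma))=\varinjlim_kH_p(G_k;L(\Gamma)).$$
The Bass–Serre tree of $G_k$ shows that $H_p(G_k;L(\Gamma))=0$ for $p\ge2$. It also embeds $H_1(G_k;L(\Gamma))$ in the direct sum of the modules $H_0(D;L(\Gamma))$, where $D$ runs over the eight edge groups. Each summand has dimension $1/|D|$. Two edge groups have order $2^{k-1}$ and six have order $2^k$, so
$$\dim_{L(\Gamma)}H_1(G_k;L(\Gamma))\le10\cdot2^{-k}.$$
The images of these modules increase to $H_1(\Gamma;L(\Gamma))$, so they all have dimension zero. By cofinality of dimension [L, Theorem 6.7], so does their union. Since $\Gamma$ is infinite, $\beta_0^{(2)}(\Gamma)=0$ as well. This proves Theorem C. ∎
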